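\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\st}{st}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\iGL}{\mathit{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
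\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\Hc}{H_{\mathrm{c}}}

\begin{document}

\title{Affinoids in the Lubin--Tate perfectoid space and\\ discrete series representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the $\ell$-adic cohomology of the fibers of the Lubin--Tate perfectoid space over the Bruhat--Tits building of $\iGL_n$, at all points and in all degrees, with no restriction on the level or the residue characteristic. The compactly supported cohomology of a fiber injects into that of the whole space, and the image is cut out by types. As a consequence, finitely many explicit affinoids, one for each divisor of $n$, realize the local Langlands and Jacquet--Langlands correspondences for all the discrete series representations.
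\end{abstract}

\section*{Introduction}
Fix a non-archimedean local field $K$ of residue characteristic $p$, an integer $n\geq 2$ and a prime $\ell\neq p$. We put $G=\iGL_n(K)$, and write $D$ for the central division algebra of invariant $1/n$. The $\ell$-adic cohomology of the Lubin--Tate tower, or equivalently of the Drinfeld tower, is described by the local Langlands correspondence (LLC) and the local Jacquet--Langlands correspondence (LJLC). The supercuspidal part is computed in \cite{Boy99} and \cite{HT}. The rest, which belongs to the other discrete series and spreads over several degrees, is computed in \cite{Boy09}. The proofs are global, and do not tell us where in the space a given class lives. Harris asks in \cite[Question 9]{Har} whether types can be found in the cohomology of analytic subspaces.

For supercuspidal representations, this has been studied family by family. Yoshida treats depth zero in \cite{Yos}, and Weinstein treats $n=2$, $p\neq 2$ in \cite{Wei}. Affinoids are attached to certain characters of unramified extensions by Boyarchenko--Weinstein in \cite{BW}, of totally tamely ramified extensions by Imai--Tsushima and Tokimoto in \cite{IT1} and \cite{Tok}, and of partially ramified extensions by Onishi in \cite{Oni} (see \cite{Tak} for other groups). In \cite{IT2}, Imai--Tsushima reach the simple supercuspidal representations which are not essentially tame. For the non-cuspidal part, Schneider--Stuhler treat the base of the Drinfeld tower in \cite{SS}. Wang describes the tame covering as a coefficient system on the building in \cite{Wang}, which is the closest predecessor of this paper. All these works rest on explicit equations.

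We treat every discrete series representation, and use no equations. Let $\cM$ be the Lubin--Tate perfectoid space, taken with all its components and modulo a uniformizer $\varpi$. It maps to the building $\cB$ of $G$, and we write $\cX_x$ for the fiber over $x$. This is an affinoid if $x$ is rational. Let $\pi=\St_k(\sigma)$ be a discrete series representation of $G/\varpi^{\bZ}$, where $n=km$ and $\sigma$ is a supercuspidal representation of $\iGL_m(K)$. Let $\rho$ be the corresponding representation of $D^{\times}$, and $t$ the number of unramified characters fixing $\pi$. In Definition \ref{def:Brho}, we give an explicit subset $\cB_{\rho}\subset\cB$ of dimension $k-1$ with a dense set of regular points. One regular point is the barycenter $x_t$ of the facet of a principal order of period $n/t$. Let $\fK_t$ be its stabilizer in $G$. We prove the following:

\begin{thmn}
Let $x$ be any point of $\cB$ and $j$ any integer.
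\begin{itemize}
\item The natural map $\Hc^j(\cX_x,\Ql)\to\Hc^j(\cM,\Ql)$ is injective.
\item The $\rho$-part $\Hc^j(\cX_x,\Ql)[\rho]$ is non-zero if and only if $x\in\cB_{\rho}$ and $n-1\leq j\leq n+k-2$.
\item If $x\in\cB_{\rho}$ is regular, this $\rho$-part is the $\lambda_x$-isotypic part of $\Hc^j(\cM,\Ql)[\rho]$, where $\lambda_x$ is a type for the Bernstein block of $\pi$ on the parahoric subgroup at $x$. At the other points, it is the sum of the spaces attached to the nearby regular points.
\item The affinoid $\cX_{x_t}$ realizes the LLC and the LJLC for $\pi$: we have
\[
 \Hom_G\Bigl(\cInd_{\fK_t}^G\Hc^{n-1}(\cX_{x_t},\Ql)\bigl(\tfrac{n-1}{2}\bigr),\pi\Bigr)
 \simeq\rho\otimes\LL(\sigma)\bigl(\tfrac{1-k}{2}\bigr).
\]
\end{itemize}
\end{thmn}

These are Theorem \ref{thm:inj}, Theorem \ref{thm:type} and Theorem \ref{thm:real}. The last factor is the cokernel of the monodromy operator on $\LL(\pi)$, and determines $\LL(\pi)$. The theorem concerns the cohomology of the affinoids themselves, that is, of the nearby cycles on their reductions. Unlike \cite{IT2}, we do not produce smooth reductions. We use Boyer's theorem as an input, so we do not obtain a local proof of the LLC. On the other hand, the theory of types in \cite{BK} is not used: the geometry constructs $\lambda_x$.

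The idea is that the apartment has a system of coordinates given by valuations of units which are invariant under the maximal unipotent subgroup. A Runge type theorem shows that each Whittaker coefficient of the cohomology has convex support in these coordinates. Each dimension of the support costs one Tate twist, which bounds the dimension by $k-1$. These two facts determine the support. The main work for $k>1$ is to show that one degenerate Whittaker coefficient detects everything, and that it is constant along its support.

Some ingredients have earlier models. The Kummer towers are modelled on the Mellin transform of Gabber--Loeser \cite{GL}, the coordinates on Lusztig's quotient of a Coxeter variety \cite{Lus}, and the use of the mirabolic subgroup to find principal orders on Bushnell \cite{Bus}. Moving vectors across walls until they are seen in a Jacquet module is a familiar device in type theory (see for example \cite{Nie}). Coefficient systems like the one in Corollary \ref{cor:res} are built algebraically in \cite{BS} and \cite{Nav}.

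Section \ref{sec:tower} fixes the setting and recalls known results. In Section \ref{sec:aff}, we prove general facts on affinoids with units. In Section \ref{sec:Wh}, we find the supports of the Whittaker coefficients. In Section \ref{sec:group}, we show that only one Bernstein block contributes. The injectivity is proved in Section \ref{sec:inj}, and the types and the correspondences are obtained in Section \ref{sec:real}.

\subsection*{Notation}
Let $q$ be the order of the residue field of $K$, and $\breve K$ the completed maximal unramified extension. Let $\bfC$ be a completed algebraic closure, with the valuation $v$ such that $v(\varpi)=1$. We put $d=n-1$. Analytic spaces are Berkovich spaces over $\bfC$. Representations are over $\Ql$, which we identify with $\mathbb{C}$, and those of subgroups of $G\times D^{\times}$ are smooth. A geometric Frobenius element of the Weil group $W_K$ acts on $\Ql(a)$ by $q^{-a}$.

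\section{Drinfeld tower}\label{sec:tower}
\subsection{Building and affinoids}
We put $V=K^n$, with basis $\varepsilon_1,\ldots,\varepsilon_n$. Norms on $V$ are written additively. An element $x\in\bR^n$ gives the norm $\sum a_i\varepsilon_i\mapsto\min_i(v(a_i)+x_i)$. Every norm is conjugate under $G$ to one of these, and its orbit is determined by the multiset $\{x_1,\ldots,x_n\}$ in $\bR/\bZ$, which we call its spectrum. The building $\cB$ is the set of norms modulo constants, and $\fa=\bR^n/\bR$ is the standard apartment. We identify a subset of $\cB$ with the set of norms representing its points.

For a subgroup $J\subset G$, let $J_x$ be the stabilizer in $J$ of a norm representing $x$. Thus $G_x$ is a parahoric subgroup. Let $U$ be the group of upper triangular unipotent matrices. Each $U$-orbit in $\cB$ meets $\fa$ in exactly one point.

Let $\Omega$ be the Drinfeld space of dimension $d$, on which the non-zero elements of $V$ are nowhere vanishing linear forms. Taking their valuations gives a proper map $\Omega\to\cB$. For $\nu\geq1$, let $\cB_{\nu}$ be the set of norms whose values on the primitive vectors of $\mathcal{O}_K^n$ differ by at most $\nu$. The inverse image of $\cB_{\nu}$ is an affinoid, on which the map to $\cB$ is given by the valuations of finitely many units $w/w'$ with $w,w'\in V$.

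Let $\cM_l$ be the Drinfeld covering of level $1+\mathfrak{p}_D^l$, divided by $\varpi^{\bZ}$. It is finite \'etale over $\Omega$ with group $D^{\times}/\varpi^{\bZ}(1+\mathfrak{p}_D^l)$. The group $G\times D^{\times}\times W_K$ acts on it, and the map $r\colon\cM_l\to\cB$ is equivariant, with $D^{\times}\times W_K$ acting trivially on $\cB$. The limit $\cM$ of this tower is the Lubin--Tate perfectoid space by \cite{FGL} and \cite{SW}. We only work at finite levels. We put
\[
 \Hc^j(\cM)=\varinjlim_l\Hc^j(\cM_l,\Ql),\qquad
 \Hc^j(\cX_x)=\varinjlim_l H^{2d-j}\bigl(r^{-1}(x),\Ql(d)\bigr)^{\vee}.
\]
If $x$ is rational, then $r^{-1}(x)$ is an affinoid domain, and the second group is its compactly supported cohomology in the sense of \cite{Hub}. Poincar\'e duality gives a map $\Hc^j(\cX_x)\to\Hc^j(\cM)$.

\subsection{Cohomology of the tower}
We fix an irreducible representation $\rho$ of $D^{\times}/\varpi^{\bZ}$, and put $H[\rho]=\Hom_{D^{\times}}(\rho^{\vee},H)$. Let $\pi=\St_k(\sigma)$ be its image under the LJLC, with $n=km$. Here $\St_k(\sigma)$ and $\Speh_k(\sigma)$ are the generalized Steinberg and Speh representations of the segment of length $k$ centered at $\sigma$. Every discrete series representation is an unramified twist of such a $\pi$. Let $\fs$ be the Bernstein block of $\pi$. We put
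\[
 \tau=\LL(\sigma)^{\vee}\bigl(\tfrac{k-n}{2}\bigr).
\]
This is an irreducible representation of $W_K$, and its Tate twists are pairwise non-isomorphic.

\begin{thm}[{Boyer \cite{Boy09}; see \cite[\S 4.1]{Dat}}]\label{thm:Boyer}
For $0\leq i\leq k-1$, we have
\[
 \Hc^{d+i}(\cM)[\rho]\simeq\pi_i\otimes\tau(-i),
\]
where $\pi_i\in\fs$ is irreducible, $\pi_0=\pi$ and $\pi_{k-1}=\Speh_k(\sigma)$. The $\rho$-part vanishes in the other degrees.
\end{thm}

Other conventions for the actions replace some factors by their duals, which does not affect the proofs. If $\tau'$ is attached to $\rho^{\vee}$ in the same way, we have
\begin{equation}\label{eq:dualtau}
 \tau'^{\vee}(-d)\simeq\tau(1-k).
\end{equation}

Let $t$ be the number of unramified characters fixing $\sigma$, or equivalently $\pi$. It divides $m$.

\begin{defn}\label{def:Brho}
For a divisor $e$ of $m$, an $e$-gon is a coset of $e^{-1}\bZ/\bZ$ in $\bR/\bZ$, with each point taken $m/e$ times. Let $\cB_{\rho}$ be the set of points whose spectrum is a sum of $k$ $(m/t)$-gons. Such a point is regular if these $k$ polygons are distinct.
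\end{defn}

We fix a non-trivial character $\psi$ of $K$. For $S\subset\{1,\ldots,n-1\}$, we define a character of $U$ by $\psi_S(u)=\psi(\sum_{i\in S}u_{i,i+1})$. If $E$ is a representation of $U$ or of $U_x$, we write $E_S$ for its $\psi_S$-coinvariants. This is an exact functor. We put
\[
 S_0=\{i\mid m\nmid i\},\qquad M=\iGL_m(K)^k.
\]
For a standard Levi subgroup $L$, let $N_L\subset U$ be the unipotent radical of the corresponding parabolic subgroup. We put $N=N_M$ and $\sigma_M=\pi_N$. Let $P_h\subset\iGL_h(K)$ be the mirabolic subgroup, whose last row is $(0,\ldots,0,1)$. We use the following facts from \cite[\S 3]{BZ} and \cite[\S 3, \S 9]{Zel}.

\begin{lem}\label{lem:BZ}
\begin{enumerate}
\item A non-zero representation of the product of the mirabolic subgroups of the blocks of $L$ has non-zero $(U\cap L,\psi_S)$-coinvariants for some $S$.
\item If $L=\prod_a\iGL_{k_am}(K)$, then $\pi_{N_L}$ and $(\pi_{k-1})_{N_L}$ are unramified twists of $\boxtimes_a\St_{k_a}(\sigma)$ and $\boxtimes_a\Speh_{k_a}(\sigma)$. We have $\dim\pi_S=1$ if $S\supset S_0$, and $\pi_S=0$ otherwise.
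\item If $E\in\fs$ is non-zero, then $E_{S_0}\neq0$.
\end{enumerate}
\end{lem}

\section{Cohomology of affinoids}\label{sec:aff}
\subsection{Valuations of units}
Let $X$ be a smooth affinoid of pure dimension $d$, and $u_1,\ldots,u_h$ units on $X$, all defined over a finite extension of $\breve K$. We put $\phi=(v(u_1),\ldots,v(u_h))\colon X\to\bR^h$.

\begin{lem}\label{lem:cons}
There is a finite partition of $\bR^h$ into relatively open rational polyhedra on which the sheaves $R^j\phi_*\bF_{\ell}$ are constant and finite.
\end{lem}
\begin{proof}
The affinoid $X$ is algebraizable by \cite[Th\'eor\`eme 7]{Elk}. By \cite[Theorem 6.5]{dJ}, it has, up to any given degree, a proper hypercovering by generic fibers of strictly semistable formal schemes. By cohomological descent and the Mayer--Vietoris spectral sequence, we may assume that $X$ is the generic fiber of a formal scheme $\mathfrak{X}$ \'etale over
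\[
 \Spf\mathcal{O}\langle T_0,\ldots,T_d\rangle/(T_0\cdots T_a-\varpi'),
\]
where $\mathcal{O}$ is a discrete valuation ring with uniformizer $\varpi'$. We may also assume that each $u_i$ is a unit of $\mathfrak{X}$ times a Laurent monomial in $T_0,\ldots,T_a$. Then $\phi$ is the map to a simplex given by $v(T_0),\ldots,v(T_a)$, followed by a rational affine map. It suffices to see that the direct image on the simplex is locally constant on each open face.

The inverse image of an open face is the tube of a stratum of the special fiber. By the topological invariance of the \'etale site, the completion of $\mathfrak{X}$ along this stratum is the product of a smooth formal scheme with $\Spf\mathcal{O}[[T_i\ (i\in I)]]/(\prod_{i\in I}T_i-\varpi')$, after one $T_i$ is multiplied by a unit. So the tube is the product of a compact space with the polyannulus over the face. The claim follows from the K\"unneth formula.
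\end{proof}

By d\'evissage, the same partition works for $\bZ/\ell^a$, and hence for $\ell$-adic coefficients.

\begin{lem}\label{lem:Runge}
Let $Y\subset\bR^h$ be a closed convex rational polyhedron. Then $H^j(\phi^{-1}(Y),\Ql)=0$ for $j>d$, and $H^d(X,\Ql)\to H^d(\phi^{-1}(Y),\Ql)$ is surjective.
\end{lem}
\begin{proof}
It suffices to use the coefficients $\bZ/\ell^a$, for which all the groups are finite. By induction, we may assume that $\phi^{-1}(Y)=X_{\geq s}$ is defined by one inequality $v(u)\geq s$, with $u$ a unit and $s\in\bQ$.

We take an affine formal model of $X_{\geq s}$ on which $u/\varpi^s$ is a function, and algebraize it. Let $\overline X$ be its special fiber, $Z\subset\overline X$ the zero locus of $u/\varpi^s$, and $\Psi$ the complex of nearby cycles. By \cite[\S 3]{Ber96}, we have
\[
 R\Gamma(\overline X,\Psi)=R\Gamma(X_{\geq s}),\qquad R\Gamma(Z,\Psi)=R\Gamma(X_{>s}).
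\]
The support of $\mathcal{H}^j(\Psi)$ has dimension at most $d-j$ by \cite[\S 4]{Ill}. We apply Artin's vanishing theorem on the affine scheme $\overline X$ to $\Psi$ and to the extension by zero of $\Psi|_{\overline X\setminus Z}$. This gives the first claim, and the surjectivity of $H^d(X_{\geq s})\to H^d(X_{>s})$ for every $s\in\bQ$.

By Lemma \ref{lem:cons}, there are rational numbers $s_0<\cdots<s_b=s$ such that $X=X_{\geq s_0}$ and $H^*(X_{>s_{i-1}})\simeq H^*(X_{\geq s_i})$ for all $i$. The second claim follows.
\end{proof}

\subsection{A complex on the building}
We fix a level through which $\rho$ factors. By Lemma \ref{lem:cons}, there is a $G$-stable rational triangulation of $\cB$, refining the facets, for which $Rr_*\bF_{\ell}$ is constructible. Indeed, we cut $\fa$ by the translates of finitely many rational hyperplanes under the extended affine Weyl group, and take the barycentric subdivision. We call its open simplices cells, and refine it when needed. Distinct faces of a cell are not conjugate under $G$. We write $b\leq c$ if $b$ is a face of $c$, and $\st(c)$ for the open star of $c$.

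Let $\cF$ be the $\rho$-part of the $\ell$-adic direct image $Rr_*\Ql$. For $x$ in a cell $c$, we put
\begin{align*}
 \cF^j(x)=\cF^j(c)&=H^j(\st(c),\cF)=H^j(r^{-1}(x),\Ql)[\rho],\\
 \cC^j(x)=\cC^j(c)&=\Hc^j(\st(c),\cF)=\Hc^j(\cX_x)[\rho].
\end{align*}
The last equality is Poincar\'e duality \cite[\S 7.3]{Ber93}. It identifies $\cC^j(c)$ with the dual of the space $\cF^{2d-j}(c)(d)$ formed with $\rho^{\vee}$.

On a bounded part of $\cB$, an open pro-$p$ subgroup of $G$ acts trivially on the sheaves $R^jr_*\bF_{\ell}$ by \cite[\S 7]{Ber94}. It acts on $Rr_*\bZ/\ell^a$ through an $\ell$-group, and hence trivially. So we can take isotypic summands of $\cF$ there under compact subgroups of $G$.

We apply Lemma \ref{lem:Runge} to $r^{-1}(\cB_{\nu})$ and a rational point of $c$, and let $\nu$ grow. We obtain
\begin{equation}\label{eq:Artin}
 \cF^j(c)=0\quad\text{for $j>d$},\qquad\cC^j(c)=0\quad\text{for $j<d$},
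\end{equation}
and the injectivity of $\cC^d(c)\to\pi\otimes\tau$. Since $\tau$ is irreducible, we can write
\[
 \cC^d(c)=\lambda_c\otimes\tau
\]
with a finite-dimensional subspace $\lambda_c=\lambda_x\subset\pi$. We have $g\lambda_c=\lambda_{gc}$ for $g\in G$, and $\lambda_c\subset\lambda_b$ for $b\leq c$.

\subsection{Kummer coverings}
Let $b$ be a cell of dimension $j$, and $J$ a closed subgroup of $G_b$. On the inverse image of the closure of $\st(b)$, we consider the units which are products of quotients $w/w'$ with $w,w'\in V$. We call two of them equivalent if their ratio $u$ satisfies $v(u-1)>0$ everywhere. Each equivalence class has a finite $J$-orbit.

We say that such units $u_1,\ldots,u_j$ are $J$-coordinates at $b$ if their classes are $J$-invariant and their valuations are affine coordinates on $b$. They exist: we choose any units with the second property, and take products over the orbits. Their Kummer classes $[u_i]$ are invariant under $J\times D^{\times}\times W_K$. We put $\Gamma=\bZ_{\ell}(1)^j$.

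\begin{lem}\label{lem:Kummer}
Let $y\in b$ be a point at which $1,v(u_1),\ldots,v(u_j)$ are linearly independent over $\bQ$. Let $Y$ be $\{y\}$ or $J\cdot[y,y')$, where $[y,y']\subset\st(b)$ is a segment of rational direction on which each $v(u_i)$ is constant. Then there is an equivariant spectral sequence
\[
 E_2^{a,i}=H^a(\Gamma,B^i)\Longrightarrow\Hc^{a+i}(Y,\cF),
\]
where $B^i$ is a finite-dimensional representation of $J\times(\Gamma\rtimes W_K)$ on which $\Gamma$ is unipotent. The classes $[u_i]$ act through the standard basis of $H^1(\Gamma,\bZ_{\ell}(1))$.

If an irreducible representation $\mu$ of $J$ occurs in $\Hc^*(Y,\cF)$, the highest and the lowest degrees in which it occurs differ by at least $j$. They differ by $j$ only if $\mu$ occurs in a single $B^i$.
\end{lem}
\begin{proof}
The units make $r^{-1}(Y)$ an analytic space over the completion $F$ of $\bfC(T_1,\ldots,T_j)$ for a Gauss valuation. The residue field of $F$ is algebraically closed, and its value group is $\bQ\oplus\bZ^j$. So the Galois group of $F$ is an extension of $\Gamma$ by a group of order prime to $\ell$.

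We adjoin all the $\ell$-power roots of the $u_i$, and take the Hochschild--Serre spectral sequence. The cohomology of this covering with coefficients $\bZ/\ell^a$ is a summand of the geometric cohomology of a difference of two compact $F$-analytic spaces. It is finite by \cite[Theorem 1.1.1]{Ber15}, and we can pass to the limit over $a$. A unit with $v(u-1)>0$ has canonical $\ell$-power roots, so the action of $J$ lifts canonically to the covering. The action of $D^{\times}\times W_K$ lifts because it fixes the $u_i$. We take the $\rho$-part and discard the non-trivial generalized eigenspaces of $\Gamma$, which have no cohomology.

If $B\neq0$ is unipotent, both $H^0(\Gamma,B)=B^{\Gamma}$ and $H^j(\Gamma,B)=B_{\Gamma}(-j)$ are non-zero. Let $i_1\leq i_2$ be the extreme indices for which $\mu$ occurs in $B^i$. Then the $\mu$-parts of $E_2^{0,i_1}$ and $E_2^{j,i_2}$ survive, which gives the last claims.
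\end{proof}

\begin{lem}\label{lem:key}
Let $\mu$ be an irreducible representation of $J$ which occurs in $\cF^*(b)$, but not in $\bigoplus_{c>b}\cF^*(c)$.
\begin{enumerate}
\item The spaces $E_0=\Hom_J(\mu,\cC^d(b))$ and $E_1=\Hom_J(\mu,\cF^d(b))$ are non-zero.
\item Assume that $E_0$ is a sum of copies of $\tau$, and $E_1$ is a sum of copies of $\tau(1-k)$. Then $j\leq k-1$. If $j=k-1$, the cup products with the $[u_i]$ give isomorphisms
\[
 \bigwedge\nolimits^{i}\Ql^{\,j}\otimes E_0(-i)\simeq\Hom_J(\mu,\cF^{d-j+i}(b))\simeq\Hom_J(\mu,\cC^{d+i}(b)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
By the assumption, $\cC^{i+j}(b)\to\Hc^{i+j}(b,\cF)=\cF^i(b)$ is an isomorphism on the $\mu$-parts. So $\mu$ occurs in $\cF^i(b)$ only for $d-j\leq i\leq d$ by \eqref{eq:Artin}. By Lemma \ref{lem:Kummer}, there is a single $B\neq0$ such that $\Hom_J(\mu,\cF^{d-j+i}(b))=H^i(\Gamma,B)$. Hence $E_0=B^{\Gamma}$ and $E_1=B_{\Gamma}(-j)$, which proves 1.

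The logarithm of the action of $\Gamma$ gives $j$ commuting $W_K$-equivariant maps $B\to B(-1)$. Let $B_a$ be the subspace killed by all the products of $a+1$ of them. Then $B_a/B_{a-1}$ embeds into a sum of copies of $B^{\Gamma}(-a)$, and so of $\tau(-a)$. For the least $a$ with $B_a=B$, it is also a non-zero quotient of $B_{\Gamma}$, which is a sum of copies of $\tau(j+1-k)$. Therefore $k-1-j=a\geq0$. If $a=0$, then $\Gamma$ acts trivially on $B$, and 2 follows.
\end{proof}

\section{Whittaker coefficients}\label{sec:Wh}
\subsection{Coordinates on the apartment}
Let $V_i$ be the span of $\varepsilon_1,\ldots,\varepsilon_i$, with the Haar measure giving $\mathcal{O}_K^i$ volume one. For a norm $\alpha$ and $2\leq i\leq n$, we put
\[
 f_i(\alpha)=\int_{V_{i-1}}\bigl(\alpha(w)-\alpha(\varepsilon_i+w)\bigr)\,dw.
\]

\begin{lem}\label{lem:f}
The map $f=(f_2,\ldots,f_n)$ on $\cB$ is $U$-invariant, and restricts to a homeomorphism $\fa\to\bR_{>0}^{d}$. On $r^{-1}(\cB_{\nu})$, a positive multiple of $f_i$ is the valuation of a product of quotients $w/w'$.
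\end{lem}
\begin{proof}
For $\alpha\in\cB_{\nu}$, the integrand vanishes outside a lattice $\Lambda$ independent of $\alpha$. Integrating the two terms separately over large lattices, we see the $U$-invariance. The function $\alpha(\varepsilon_i+w)$ on $\Lambda$ and the function $\alpha(w)$ on $\Lambda\setminus\varpi\Lambda$ are locally constant, uniformly in $\alpha$. Since $\alpha(\varpi w)=\alpha(w)+1$, the integral is a finite rational combination of values of $\alpha$, with coefficients of sum zero. This gives the last claim.

For $x\in\bR^n$, we have
\begin{equation}\label{eq:F}
 f_i(x)=F_i(x_i),\quad\text{where}\quad F_i(s)=\int_s^{\infty}\prod_{j<i}q^{-\lceil s'-x_j\rceil}\,ds'.
\end{equation}
The function $F_i$ depends only on $x_1,\ldots,x_{i-1}$, and decreases strictly from $\infty$ to $0$. Hence $f|_{\fa}$ is a homeomorphism.
\end{proof}

In particular, $f$ is rational and affine on each closed chamber.

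Let $Y\subset\fa$ be bounded, and let $U'\subset U$ be a compact open subgroup containing $U_y$ for all $y\in Y$. Then $UY$ is the disjoint union of the translates of $U'Y$ by $U/U'$. Let $\cW_S$ be the $\psi_S$-isotypic summand of the direct image of $\cF$ under $U'Y\to Y$. It is independent of $U'$ and compatible with enlarging $Y$. For a cell $c\subset\fa$, the stalks of $\cW_S$ on $c$ have cohomology $\cF^j(c)_S$, and
\begin{equation}\label{eq:W}
 \Hc^j(\st(c)\cap\fa,\cW_S)=\cC^j(c)_S,\qquad
 \varinjlim_{Y\ \mathrm{open}}\Hc^j(Y,\cW_S)=\Hc^j(\cM)[\rho]_S.
\end{equation}

\begin{lem}\label{lem:WRunge}
Let $Y\subset\fa$ be a subset such that $f(Y)$ is a compact convex rational polytope. Then $H^d(Y,\cW_S)$ is zero or isomorphic to $\tau(1-k)$, and it surjects onto $\cF^d(y)_S$ for every rational $y\in Y$. Further, $\cC^d(c)_S\to\pi_S\otimes\tau$ is injective for every cell $c\subset\fa$.
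\end{lem}
\begin{proof}
For large $\nu$, the set $U'Y$ is open and closed in $\cB_{\nu}\cap f^{-1}(f(Y))$. So $H^d(\cB_{\nu},\cF)\to H^d(U'Y,\cF)$ is surjective by Lemma \ref{lem:Runge} and Lemma \ref{lem:f}. We take duals, and let first $\nu$ and then $U'$ grow. We obtain an injection
\[
 H^d(Y,\cW_S)^{\vee}\hookrightarrow(\pi^{\vee})_{U,\psi_S^{-1}}\otimes\tau'(d),
\]
compatible with inclusions of the sets $Y$. The first claims follow from Lemma \ref{lem:BZ} and \eqref{eq:dualtau}. The last claim is this injection for $\rho^{\vee}$, $\psi^{-1}$ and a point.
\end{proof}

\subsection{Supports}
Let $Z_S\subset\fa$ be the union of the closures of the cells with $\cF^*(c)_S\neq0$.

\begin{prop}\label{prop:Z}
The set $Z_S$ is non-empty if and only if $S\supset S_0$. In this case, $f(Z_S)$ is convex of dimension at most $k-1$. For all cells $b\leq c$ in $Z_S$, the maps
\[
 \cC^d(c)_S\to\cC^d(b)_S\to\pi_S\otimes\tau,\qquad\cF^d(b)_S\to\cF^d(c)_S
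\]
are isomorphisms of non-zero spaces.
\end{prop}
\begin{proof}
If $S\supset S_0$, then $Z_S\neq\emptyset$ by \eqref{eq:W}. Conversely, let $c$ be a maximal cell of $Z_S$. Lemma \ref{lem:key} applies to $c$, $J=U_c$ and $\mu=\psi_S$. Together with Lemma \ref{lem:WRunge}, it shows that $\cC^d(c)_S\simeq\pi_S\otimes\tau\neq0$ and $\dim c\leq k-1$. So $S\supset S_0$. This isomorphism factors through $\cC^d(b)_S$ for $b\leq c$, which gives the claim on $\cC^d$. By duality, the set $Z_S$ does not change if we replace $(\rho,\psi)$ by $(\rho^{\vee},\psi^{-1})$. The claim on $\cF^d$ follows.

Let $y_1,y_2\in Z_S$ be rational, and $Y\subset\fa$ the inverse image of the segment $[f(y_1),f(y_2)]$. Assume that $Y\not\subset Z_S$. We cut $Y$ into $Y_1\ni y_1$ and $Y_2\ni y_2$ at a rational point outside $Z_S$. Then
\[
 H^d(Y,\cW_S)=H^d(Y_1,\cW_S)\oplus H^d(Y_2,\cW_S).
\]
By Lemma \ref{lem:WRunge}, both summands are non-zero and the sum is irreducible, which is absurd. Since the rational points are dense in $Z_S$, we obtain the convexity.
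\end{proof}

We put $A=Z_{S_0}$. We divide the indices $1,\ldots,n$ into $k$ consecutive blocks of size $m$. We will use the following fact twice:
\begin{equation}\label{eq:deep}
 \parbox{0.82\textwidth}{If $S\supset S_0$ and $U'\subset U$ is compact, there is $\zeta$ in the center of $M$ such that $\psi_S=\psi_{S_0}$ on $\zeta U'\zeta^{-1}$.}
\end{equation}

\begin{lem}\label{lem:A}
The set $A$ is defined by prescribing the values of $f_2,\ldots,f_m$ and, in each of the other blocks, the ratios of the $f_i$. For $S\supset S_0$, the set $Z_S$ is contained in $A$ and has dimension $k-1$.
\end{lem}
\begin{proof}
The center of $M$ fixes $\psi_{S_0}$, and hence preserves $A$. By \eqref{eq:F}, subtracting $1$ from $x_i$ for all $i>am$ multiplies $f_i$ by $q^{am}$ for $i>am$, and does not change the other $f_i$. So $f(A)$ is stable under scaling the last $k-1$ blocks independently by the powers of some fixed power of $q$. Being convex, it is stable under all positive scalings of these blocks. An orbit of these scalings is the intersection of $\bR_{>0}^d$ with an affine subspace of dimension $k-1$. By Proposition \ref{prop:Z}, $f(A)$ is one orbit.

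Let $c\subset A$ be a cell of dimension $k-1$, and take $\zeta$ as in \eqref{eq:deep} for $U_c$. Then $\cF^*(\zeta c)_S=\cF^*(\zeta c)_{S_0}\neq0$. So the convex set $f(Z_S)$, whose dimension is at most $k-1$, contains a non-empty open subset of $f(A)$. The second claim follows.
\end{proof}

Let $\fa_M\subset\bR^n$ be the space of vectors which are constant on each block.

\begin{prop}\label{prop:shape}
There are a divisor $e$ of $m$ and $\xi\in\bR^n$ such that $A=\xi+\fa_M$ and the spectrum of each block of $\xi$ is an $e$-gon. The support of $\cF$ is $GA$.
\end{prop}
\begin{proof}
If $\cF^*(y)\neq0$, we apply Lemma \ref{lem:BZ} to $\bigoplus_{y'\in Gy}\cF^*(y')$. We see that $Gy$ meets some $Z_S\subset A$. This gives the last claim.

The norms in $A$ are parametrized by $x_1,x_{m+1},\ldots,x_{(k-1)m+1}$, and the first $a$ blocks depend only on the first $a$ parameters. We show two properties.

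(a) \emph{Let $x\in A$, let $h$ be a multiple of $m$, and $i\leq h\leq n$. Then there is $x'\in A$ such that $x'_h=x_i$, and $(x'_1,\ldots,x'_h)$ has the same spectrum as $(x_1,\ldots,x_h)$.}

Let $U^h\subset U$ be the subgroup whose upper left $h\times h$ block is trivial. The group $\iGL_h(K)$ normalizes $U^h$ and fixes $\psi_{S_0}|_{U^h}$. Let $y$ be obtained from $x$ by exchanging $x_i$ and $x_h$. The sum of the $(U^h_{y'},\psi_{S_0})$-coinvariants of $\cF^*(y')$ over the norms $y'\in P_hy$ is a non-zero representation of $P_h$. By Lemma \ref{lem:BZ}, some $x'\in P_hy$ lies in some $Z_S\subset A$. Since $P_h$ preserves the quotient norm on $V_h/V_{h-1}$, we have $x'_h=x_i$.

(b) \emph{Let $1\leq a<k$. If the first $a$ blocks of $x\in A$ are fixed, every coordinate in the next block is a strictly increasing function of $x_{am+1}$.}

We have $F_i(s+1)=q^{1-i}F_i(s)$. So the ratio $F_i(s)/f_i$ determines $\lceil s-x_i\rceil$. Changing the variable in \eqref{eq:F}, we obtain
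\[
 F_{i+1}(s)/f_i=\eta_i\bigl(F_i(s)/f_i\bigr)
\]
with a strictly increasing function $\eta_i$ independent of $x$. Let $i$ be in the block of $am+1$. Since the ratios of the $f_i$ in this block are fixed, $F_i/f_i$ is a fixed strictly increasing function of $F_{am+1}/f_{am+1}$. Evaluating at $x_i$, we see that $F_{am+1}(x_i)/F_{am+1}(x_{am+1})$ is constant on $A$. This proves (b).

The first block of $x\in A$ is independent of $x$ up to translation. By (a) with $h=m$, its spectrum is invariant under translation by $x_i-x_m$ for all $i\leq m$. So it is an $e$-gon for some $e$.

Assume that the spectra $E_1,\ldots,E_a$ of the first $a$ blocks are always $e$-gons, and let $E$ be that of the next block. By (b), the multisets $E_1,\ldots,E_a,E$ are disjoint on a dense subset of $A$. At such a point, (a) with $h=(a+1)m$ and $i=1$ gives
\[
 E_1+\cdots+E_a+E=E'_1+\cdots+E'_a+E',
\]
where the $E'_j$ are $e$-gons and $E'$ meets $E_1$. Comparing multiplicities, we see that $E_1$ does not occur among the $E'_j$, and that each of $E_2,\ldots,E_a$ occurs at most once. So some $E'_j$ is disjoint from $E_1,\ldots,E_a$, and therefore equals $E$. By continuity, $E$ is an $e$-gon everywhere on $A$.

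Finally, the differences of the coordinates in a block are continuous on $A$ with values in $e^{-1}\bZ$. Hence they are constant.
\end{proof}

\section{Group action on the cohomology}\label{sec:group}
\subsection{Action of the Levi subgroup}
Let $L\supset M$ be a standard Levi subgroup. The set $L\fa$ represents the $N_L$-orbits in $\cB$. For $y\in L\fa$, let $\lambda_{L,y}$ be the coinvariants of $\lambda_y$ under $(N_L)_y$. We put
\[
 Q_{L,y}=\cInd_{L_y}^L\lambda_{L,y}=\bigoplus_{y'\in Ly}\lambda_{L,y'},
\]
where $y'$ runs over norms. The inclusions $\lambda_{y'}\subset\pi$ give a canonical map $Q_{L,y}\to\pi_{N_L}$. By Lemma \ref{lem:BZ}, Proposition \ref{prop:Z} and Lemma \ref{lem:A}, we have
\begin{equation}\label{eq:LA}
 \lambda_{L,y}\neq0\iff y\in LA,
\end{equation}
and the canonical map is non-zero in this case. The group $M_y$ is independent of $y\in A$ by Proposition \ref{prop:shape}.

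\begin{prop}\label{prop:M}
For $y\in A$, the representation $Q_{M,y}$ lies in the Bernstein block of $\sigma_M$, and $\dim\Hom_M(Q_{M,y},\sigma_M)=1$. Further, we have $e=m/t$ and $GA=\cB_{\rho}$.
\end{prop}
\begin{proof}
We put $P=P_m^k\subset M$. It preserves the last coordinate of each block, so $Py\cap A=\{y\}$. We consider the map of representations of $P$
\begin{equation}\label{eq:Kir}
 \cInd_{P_y}^P\lambda_{M,y}\to\sigma_M.
\end{equation}
For $S\subsetneq S_0$, the $\psi_S$-coinvariants of both sides vanish. For $S=S_0$, the map gives an isomorphism of lines by Proposition \ref{prop:Z}. By Lemma \ref{lem:BZ}, \eqref{eq:Kir} is an isomorphism of irreducible representations. Hence $\lambda_{M,y}$ is irreducible under $P_y$, injects into $\sigma_M$, and has multiplicity one there.

If $b\leq c$ are cells of $A$, the image of $\lambda_c$ in $\sigma_M$ is contained in that of $\lambda_b$. They are equal by irreducibility. So the image $\theta$ of $\lambda_{M,y}$ is independent of $y$, and is stable under the stabilizer $\fK$ of $A$ in $M$. The group $\fK$ is the product of the normalizers of $k$ principal orders of period $e$. Such a normalizer is transitive on the non-zero row vectors. So $M=P\fK$, and $P\cap\fK=P_y$. Now \eqref{eq:Kir} shows that $\sigma_M=\cInd_{\fK}^M\theta$.

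The valuations of the determinants identify $\fK/M_y$ with $((m/e)\bZ)^k$. If an irreducible representation of $M$ contains $\theta|_{M_y}$, it contains a twist of $\theta$ by a character of this lattice, and is therefore an unramified twist of $\sigma_M$. This proves the first claim.

By multiplicity one, an unramified character of $M$ fixes $\sigma_M$ if and only if it is trivial on $\fK$. Hence $t^k=(m/e)^k$. The last equality follows from Proposition \ref{prop:shape}.
\end{proof}

\subsection{Bernstein block}
We say that an irreducible representation $\mu$ of $G_x$ is typical if every irreducible representation of $G$ containing it lies in $\fs$. This is equivalent to $\cInd_{G_x}^G\mu\in\fs$. We call the cells of dimension $k-1$ in $\cB_{\rho}$ top cells.

\begin{lem}\label{lem:typ}
All the irreducible constituents of $\lambda_x$ are typical.
\end{lem}
\begin{proof}
We put $\cQ=\bigoplus_c\lambda_c$, where $c$ runs over all the cells. This is a finitely generated representation of $G$. It suffices to show that $\cQ\in\fs$, because an irreducible representation containing a constituent of $\lambda_x$ is an unramified twist of a quotient of $\cQ$. Let $z$ be the idempotent of the Bernstein center attached to the complement of $\fs$.

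By \eqref{eq:LA}, $\cQ_N$ is a sum of quotients of the $Q_{M,y}$ with $y\in A$. By Proposition \ref{prop:M} and Frobenius reciprocity, we have $(z\cQ)_N=0$. So $z$ kills $\cQ_{S_0}$.

Assume that $z\cQ\neq0$. Then $I=z\cQ_S\neq0$ for some $S\supset S_0$. By Proposition \ref{prop:Z}, $\cQ_S$ has a basis $\delta_c$ indexed by the cells of $Z_S$, all mapping to the same non-zero element of $\pi_S$. Let $\Sigma$ be the set of cells at which some element of $I$ has a non-zero coefficient. We show that $\Sigma$ contains every top cell of $Z_S$, and then that it misses one.

The representation $\pi$ is unitary. For a $G$-orbit $\mathfrak{o}$ of cells, we define $G$-endomorphisms $\partial$ and $\partial^*$ of $\cQ$. The first is the sum of the inclusions $\lambda_c\to\lambda_b$, and the second is the sum of the orthogonal projections $\lambda_b\to\lambda_c$, over the pairs $b\leq c$ with $b\in\mathfrak{o}$ and $c$ a top cell. Both preserve $I$. A top cell has at most one face in $\mathfrak{o}$. For such pairs in $Z_S$, we have
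\[
 \partial\delta_c=\delta_b,\qquad\partial^*\delta_b=\sum_c a_{b,c}\delta_c\quad\text{with all $a_{b,c}\neq0$}.
\]
To see the non-vanishing, we represent $\delta_b$ and $\delta_c$ by $\psi_S$-eigenvectors $w_b\in\lambda_b$ and $w_c\in\lambda_c$ for $U_b$ and $U_c$. Then $a_{b,c}\delta_c$ is $[U_b:U_c]$ times the class of the projection of $w_b$ to $\lambda_c$, which is a multiple of $w_c$. It is non-zero since $\langle w_b,w_c\rangle\neq0$, the vector $w_b$ being the $\psi_S$-average of $w_c$ over $U_b$.

Using $\partial^*$, we see that, if $b\in\Sigma$, all the top cells $c\geq b$ of $Z_S$ lie in $\Sigma$. In particular, $\Sigma$ contains a top cell. Let $c\in\Sigma$ and $c'\notin\Sigma$ be top cells of $Z_S$ with a common face $b$ of codimension one. They are the only top cells of $Z_S$ containing $b$. Using $\partial$, we obtain $b\in\Sigma$, and then $c'\in\Sigma$, which is absurd. Since $f(Z_S)$ is convex, $\Sigma$ contains all the top cells of $Z_S$.

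We measure distances between cells by their barycenters. There is $R$ such that, for all $b$, the space $z\lambda_b$ is supported within distance $R$ of $b$. We take a top cell $c_0\subset A$, and a compact subgroup $U'\subset U$ containing the elements which move $c_0$ by at most $2R$. We take $\zeta$ as in \eqref{eq:deep}. Then $c=\zeta c_0$ is a top cell of $Z_S$. For a cell $b\subset\fa$ and $w\in\lambda_b$, the component at $c$ of the class of $zw$ in $\cQ_S$ is
\[
 \sum_{u\in U/U_c}\psi_S(u)\,u^{-1}(zw)_{uc}\in(\lambda_c)_S.
\]
If $u$ contributes, $uc$ is within distance $R$ of $b$. So is $c$, because the retraction onto $\fa$ does not increase distances. Hence $u\in\zeta U'\zeta^{-1}$. Therefore the sum does not change if we replace $S$ by $S_0$, and it vanishes. This gives $c\notin\Sigma$, a contradiction.
\end{proof}

\begin{prop}\label{prop:typ}
Let $\mu$ be an irreducible representation of $G_x$ occurring in $\cF^*(x)$ or $\cC^*(x)$. Then $\mu$ is typical. In particular, there is $g\in G$ such that $gx\in A$ and $({}^g\mu)_{S_0}\neq0$.
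\end{prop}
\begin{proof}
If $b\leq c$, the induction from $G_c$ to $G_b$ of a typical representation has only typical constituents. Let $b$ be a cell of maximal dimension such that $\cF^*(b)$ contains a representation $\mu$ which is not typical. Then Lemma \ref{lem:key} applies with $J=G_b$, and shows that $\mu$ occurs in $\lambda_b$. This contradicts Lemma \ref{lem:typ}. The claim for $\cC^*$ follows by filtering the star by its cells. The last claim is Lemma \ref{lem:BZ} applied to $\cInd_{G_x}^G\mu$.
\end{proof}

\section{Comparison with the tower}\label{sec:inj}
\begin{prop}\label{prop:const}
The cohomology sheaves of $\cW_{S_0}$ are constant on $A$. For $x\in A$, the map $\cC^j(x)_{S_0}\to\Hc^j(\cM)[\rho]_{S_0}$ is an isomorphism for every $j$.
\end{prop}
\begin{proof}
The second claim follows from the first and \eqref{eq:W}, since $A\simeq\bR^{k-1}$. We write $\cW$, $F^i(c)$ and $C^i(c)$ for $\cW_{S_0}$, $\cF^i(c)_{S_0}$ and $\cC^i(c)_{S_0}$, and put $s=k-1$.

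Let $b\subset A$ be a cell of dimension $j<s$, and $c>b$ a top cell of $A$. We show that $F^*(b)\to F^*(c)$ is an isomorphism, by descending induction on $j$. We take $y\in b$ and $y'\in c$ as in Lemma \ref{lem:Kummer} for $J=U_b$, and put $\cK=R\Gamma_{\mathrm{c}}([y,y'),\cW)$. We have an exact sequence
\begin{equation}\label{eq:K}
 H^i(\cK)\to F^i(b)\to F^i(c)\to H^{i+1}(\cK).
\end{equation}
By Lemma \ref{lem:Kummer}, it suffices to show that $H^i(\cK)=0$ unless $d-j\leq i\leq d-1$.

We take another top cell $c'>b$ of $A$, and put $Y=(\st(b)\cap A)\setminus c'$. This is the product of $b$ with the open cone over a sphere from which an open simplex of maximal dimension is removed. The base of this cone is contractible, and $\cW$ is locally constant on it by the induction hypothesis. Hence $R\Gamma_{\mathrm{c}}(Y,\cW)\simeq\cK[-j]$, and we have an exact sequence
\[
 C^i(c')\to C^i(b)\to H^{i-j}(\cK)\to C^{i+1}(c').
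\]
The first two terms vanish for $i<d$, and the first map is an isomorphism for $i=d$ by Proposition \ref{prop:Z}. So $H^i(\cK)=0$ for $i<d-j$, and $H^{d-j}(\cK)$ embeds into $C^{d+1}(c')$. The latter is $\tau(-1)^{\oplus s}$ by Lemma \ref{lem:key}.

We have $F^{d-s}(c)\simeq\tau$ by Lemma \ref{lem:key}. Since $d-s+1\leq d-j$, every $W_K$-equivariant map from $\tau$ to $H^{d-s+1}(\cK)$ is zero. So $F^{d-s}(b)\to F^{d-s}(c)$ is surjective by \eqref{eq:K}.

By Lemma \ref{lem:f}, there are units over the closure of $\st(b)$ whose valuations are positive multiples of $f_{m+1},f_{2m+1},\ldots,f_{sm+1}$. Taking products over orbits, we may assume that their classes are $U_b$-invariant. They are $U_c$-coordinates at $c$ by Lemma \ref{lem:A}. Their Kummer classes act compatibly on $F^*(b)$ and $F^*(c)$, and generate $F^*(c)$ from $F^{d-s}(c)$ by Lemma \ref{lem:key}. Therefore $F^*(b)\to F^*(c)$ is surjective, with kernel $H^*(\cK)$. This kernel vanishes in the degrees $\geq d$ by \eqref{eq:Artin} and Proposition \ref{prop:Z}.
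\end{proof}

\begin{thm}\label{thm:inj}
Let $x\in\cB$ and $j\in\bZ$.
\begin{enumerate}
\item The map $\Hc^j(\cX_x)\to\Hc^j(\cM)$ is injective.
\item We have $\Hc^j(\cX_x)[\rho]\neq0$ if and only if $x\in\cB_{\rho}$ and $d\leq j\leq d+k-1$.
\item The space $\Hc^j(\cX_x)[\rho]$ is the sum of the spaces $\Hc^j(\cX_y)[\rho]$, where $y$ runs over the regular points of $\cB_{\rho}$ in any sufficiently small neighborhood of $x$.
\end{enumerate}
\end{thm}
\begin{proof}
Since $\rho$ is arbitrary, it suffices to prove 1 for the $\rho$-part. Assume that the kernel $E\subset\cC^j(x)$ is non-zero. By Proposition \ref{prop:typ}, after translating $x$, we have $x\in A$ and $E_{S_0}\neq0$. This contradicts Proposition \ref{prop:const}.

Claim 2 follows from 1, Theorem \ref{thm:Boyer}, Proposition \ref{prop:const} and the fact that the support of $\cF$ is $GA=\cB_{\rho}$.

The points of a top cell are regular, because the non-regular points of $A$ lie on walls not containing $A$. We consider the cokernel of $\bigoplus_c\cC^j(c)\to\cC^j(x)$, where $c$ runs over the top cells whose closure contains $x$. For $x\in A$, its $\psi_{S_0}$-coinvariants vanish by Proposition \ref{prop:const}. So it vanishes for all $x$ by Proposition \ref{prop:typ}, which gives 3.
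\end{proof}

\begin{cor}\label{cor:res}
For $0\leq i\leq k-1$, the cellular chain complex
\[
 0\to\bigoplus_{\dim c=k-1}\cC^{d+i}(c)\to\cdots\to\bigoplus_{\dim c=0}\cC^{d+i}(c)\to\Hc^{d+i}(\cM)[\rho]\to0
\]
is a resolution by finitely generated projective representations of $G/\varpi^{\bZ}$ lying in $\fs$.
\end{cor}
\begin{proof}
The terms are compactly induced, and lie in $\fs$ by Proposition \ref{prop:typ}. So we may check the exactness on the $\psi_{S_0}$-coinvariants. These form the augmented chain complex of $A$ with constant coefficients.
\end{proof}

\section{Geometric realization}\label{sec:real}
\begin{lem}\label{lem:reg}
If $x\in\cB_{\rho}$ is regular, we have
\[
 \cC^{d+i}(x)\simeq\lambda_x^{\oplus\binom{k-1}{i}}\otimes\tau(-i)
\]
as representations of $G_x\times W_K$. Further, $\dim(\pi_i)_{S_0}=\binom{k-1}{i}$.
\end{lem}
\begin{proof}
For a point of a top cell, the first claim follows from Lemma \ref{lem:key} with $J=G_x$. Its assumptions on $\cC^d$ and $\cF^d\simeq\cC^{d+k-1}$ hold by Theorem \ref{thm:inj}.

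In general, each point of the spectrum of $x$ has multiplicity $t$, and cannot split within $\cB_{\rho}$. So, near $x$, the set $\cB_{\rho}$ is an affine space of dimension $k-1$ inside the facet of $x$. Let $c$ be a top cell whose closure contains $x$. Then $G_c=G_x$, and $gx\in A$ implies $gc\subset A$. Hence $\cC^j(c)=\cC^j(x)$ by Proposition \ref{prop:typ} and Proposition \ref{prop:const}.

The second claim follows by taking $\psi_{S_0}$-coinvariants at a regular point of $A$.
\end{proof}

Let $y\in A$ be regular, and let $M\subset L'\subset L$ be standard Levi subgroups. By \eqref{eq:LA}, we have
\begin{equation}\label{eq:Mackey}
 (Q_{L,y})_{L\cap N_{L'}}\simeq\bigoplus_{y'}Q_{L',y'},
\end{equation}
where $y'\in A$ runs over representatives of the $L'$-orbits of norms in $Ly\cap L'A$. These orbits correspond to the ways of distributing the distinct $e$-gons of each block of $L$ among the blocks of $L'$ inside it.

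\begin{prop}\label{prop:one}
For regular $y\in A$ and $L\supset M$, we have $\dim\Hom_L(Q_{L,y},\pi_{N_L})=1$.
\end{prop}
\begin{proof}
The functor $\Hom_L(Q_{L,y},-)=\Hom_{L_y}(\lambda_{L,y},-)$ is exact, and insensitive to unramified twists. The case $L=M$ is Proposition \ref{prop:M}.

Assume that $L$ has one block of size $2m$, and the others of size $m$. Up to unramified twists, $\pi_{N_L}$ and $(\pi_{k-1})_{N_L}$ are the two constituents of a representation $I$ parabolically induced from an unramified twist of $\sigma_M$. We have $\dim\Hom_L(Q_{L,y},I)=2$ by Frobenius reciprocity and \eqref{eq:Mackey}. The canonical map $Q_{L,y}\to\pi_{N_L}$ is non-zero. By Lemma \ref{lem:reg} and Proposition \ref{prop:const}, the cohomology in degree $d+k-1$ gives a map $\lambda_y\to\pi_{k-1}$ which is non-zero on the $\psi_{S_0}$-coinvariants. So $Q_{L,y}$ has a non-zero map to $(\pi_{k-1})_{N_L}$ as well. Hence both multiplicities are one.

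For general $L$, we take $\varphi\colon Q_{L,y}\to\pi_{N_L}$. On each summand $Q_{M,y'}$ of \eqref{eq:Mackey}, it induces a multiple $a(y')$ of the canonical map to $\sigma_M$. By the previous case, $a(y')$ does not change when the $e$-gons of two adjacent blocks of $M$ inside a block of $L$ are exchanged. So $a(y')$ is a constant $a$. The difference of $\varphi$ and $a$ times the canonical map vanishes on the $(L\cap N)$-coinvariants, and is therefore not surjective. It is zero, since $\pi_{N_L}$ is irreducible.
\end{proof}

\begin{thm}\label{thm:type}
Let $x\in\cB_{\rho}$ be regular. Then $\lambda_x$ is an irreducible representation of $G_x$, and has multiplicity one in $\pi$. It is a type for $\fs$, that is, an irreducible representation of $G$ contains $\lambda_x$ if and only if it lies in $\fs$. For every $j$, the space $\Hc^j(\cX_x)[\rho]$ is the $\lambda_x$-isotypic part of $\Hc^j(\cM)[\rho]$.
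\end{thm}
\begin{proof}
We may assume that $x\in A$. We have $\lambda_x\subset\pi$, and $\dim\Hom_{G_x}(\lambda_x,\pi)=1$ by Proposition \ref{prop:one}. This gives the first claim. We show that
\begin{equation}\label{eq:mult}
 \dim\Hom_{G_x}(\lambda_x,\pi')=\dim\pi'_{S_0}
\end{equation}
for every $\pi'\in\fs$ of finite length. Both sides are additive in $\pi'$. By \cite{Zel}, the Grothendieck group of $\fs$ is spanned by the representations induced from the unramified twists of $\pi_{N_L}$, where $L=\prod_a\iGL_{k_am}(K)$. For these, the left hand side is $k!/\prod_ak_a!$ by \eqref{eq:Mackey} and Proposition \ref{prop:one}. The right hand side is the same by the geometric lemma of \cite{BZ}.

Now $\lambda_x$ is a type by \eqref{eq:mult}, Lemma \ref{lem:BZ} and Lemma \ref{lem:typ}. By \eqref{eq:mult} and Lemma \ref{lem:reg}, it has the same multiplicity in $\cC^{d+i}(x)$ and in $\pi_i\otimes\tau(-i)$. The last claim follows from Theorem \ref{thm:inj}.
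\end{proof}

For a divisor $t$ of $n$, let $x_t\in\cB$ be a point whose spectrum is $(t/n)\bZ/\bZ$ with each point taken $t$ times. Its stabilizer $\fK_t$ is the normalizer of a principal order of period $n/t$, and $v(\det\fK_t)=t\bZ$. The stabilizer of the affinoid $\cX_{x_t}$ is $\fK_t\times D^{\times}\times W_K$. We put
\[
 \Pi_t=\cInd_{\fK_t}^G\Hc^{n-1}(\cX_{x_t})\Bigl(\frac{n-1}{2}\Bigr).
\]

\begin{thm}\label{thm:real}
Let $\pi=\St_k(\sigma)$ be a discrete series representation of $G/\varpi^{\bZ}$ fixed by exactly $t$ unramified characters, and let $\rho$ correspond to $\pi$ under the LJLC. Then we have
\[
 \Hom_G(\Pi_t,\pi)\simeq\rho\otimes\LL(\sigma)\Bigl(\frac{1-k}{2}\Bigr)
\]
as representations of $D^{\times}\times W_K$.
\end{thm}
\begin{proof}
For an irreducible representation $\rho_1$ of $D^{\times}/\varpi^{\bZ}$, we write $\pi(\rho_1)$, $\tau(\rho_1)$ and $\lambda(\rho_1)$ for the objects $\pi$, $\tau$ and $\lambda_{x_t}$ attached to it. By Frobenius reciprocity, we have
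\[
 \Hom_G(\Pi_t,\pi)\simeq\prod_{\rho_1}\Hom_{\fK_t}(\lambda(\rho_1),\pi)\otimes\rho_1\otimes\tau(\rho_1)^{\vee}\Bigl(\frac{1-n}{2}\Bigr).
\]
If $\rho_1$ contributes, then $\pi$ and $\pi(\rho_1)$ are discrete series representations in the same block by Lemma \ref{lem:typ}. So $\pi(\rho_1)=\pi\otimes(\chi\circ\det)$ with $\chi$ unramified.

For such $\rho_1$, the spectrum of $x_t$ is a sum of $k$ distinct $(m/t)$-gons, and $x_t$ is a regular point of $\cB_{\rho_1}$. By Theorem \ref{thm:type}, the $G_{x_t}$-equivariant maps $\lambda(\rho_1)\to\pi$ are the multiples of the inclusion of the underlying spaces. This inclusion is $\fK_t$-equivariant if and only if $\chi^t=1$, that is, if and only if $\pi(\rho_1)\simeq\pi$. Hence only $\rho$ contributes, and it does so once. The claim follows from the definition of $\tau$.
\end{proof}

\end{document}
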